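\documentclass[10pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{{\mathbb R}}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\cs}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\let\pa\partial
\let\ga\gamma
\let\de\delta
\let\ep\varepsilon
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Landau equation with large data]{Wave Structure of the Landau Equation with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time wave structure of the nonlinear Landau equation in $\R^3$ for integrable perturbations of a Maxwellian of arbitrary size. For the screened Coulomb interaction, in which the Coulomb logarithm keeps its dependence on the relative speed, every renormalized solution with finite relative entropy converges at the diffusive scale to an explicit sum of Huygens, diffusion and Riesz waves. No smallness, regularity or a priori bound is assumed. The same holds for all power laws $-3\le\ga\le1$ under an upper bound on one velocity moment. For the Coulomb kernel with constant logarithm, a bounded mass density is enough. The main step shows that the regular and the singular parts of the gas exchange only a finite amount of mass, momentum and energy over all time. Entropy dissipation estimates, compensated integrability and a dual Chapman--Enskog expansion are the main tools.
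\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The models}
We consider the Cauchy problem
\begin{equation}\label{landau}
\pa_tF+\xi\cdot\nabla_xF=\nabla_\xi\cdot\int_{\R^3}\Phi(\xi-\xi_*)\big(F_*\nabla_\xi F-F\nabla_{\xi_*}F_*\big)d\xi_*,\qquad F|_{t=0}=F_0,
\end{equation}
for a density $F(t,x,\xi)\ge0$ with $x,\xi\in\R^3$. Here $F_*=F(t,x,\xi_*)$, $\Phi(z)=B(|z|)S(z)$, and $S(z)$ is the orthogonal projection onto $z^\perp$. Two types of kernel are treated:
\[
\text{(S)}\quad B(r)=\frac1r\log\Big(1+\frac{r^4}{r_D^4}\Big),\ \ r_D>0;\qquad\qquad
\text{(P)}\quad B(r)=r^{\ga+2},\ \ -3\le\ga\le1 .
\]
Up to a constant, the screened Coulomb kernel (S) is $r^3$ times the momentum transfer cross section of Rutherford scattering with impact parameters below a fixed screening length (see e.g.\ \cite{BT}). Freezing the logarithm gives (P) with $\ga=-3$.

At spatial infinity the gas is in the state $\mu(\xi)=(2\pi)^{-3/2}e^{-|\xi|^2/2}$. With $\jx=(1+|\xi|^2)^{1/2}$, our only assumptions on the data are
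\begin{equation}\label{data}
H(F_0):=\iint\Big(F_0\log\frac{F_0}\mu-F_0+\mu\Big)d\xi dx<\infty,\qquad \iint\jx^2|F_0-\mu|\,d\xi dx<\infty .
\end{equation}
Thus $F_0$ may be unbounded and may contain vacuum.

For the linearized equation with $-2\le\ga\le1$, Wang and Wu \cite{WW} showed that a localized disturbance splits into three parts: a Huygens wave on the sound cone, a diffusion wave at the origin, and a Riesz wave in between. We ask whether the nonlinear equation has the same large time behavior, however large the disturbance is.

\subsection{Main results}
We first fix the notation. We write $\langle f,\varphi\rangle=\int f\varphi\,d\xi$, and $\hat f(\eta)=\int e^{-ix\cdot\eta}f\,dx$. The cut-off $\chi:\R\to[0,1]$ is smooth and non-increasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Let $\mathcal P$ be the space of functions $\varphi\in C^2(\R^3_\xi)$ such that $\varphi$, $\nabla\varphi$ and $\nabla^2\varphi$ grow at most polynomially. We put
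\[
w(\xi)=B(\jx),\qquad a=\int wF\,d\xi .
\]
If $\sqrt F\in H^1_{loc}(\R^3_\xi)$, we set $X=\nabla_\xi\log F$ on $\{F>0\}$ and $X=0$ elsewhere. The collision flux and the entropy dissipation are
\[
j=F\int F_*\Phi\,(X-X_*)\,d\xi_*,\qquad D=\frac12\iint FF_*\,\Phi\,(X-X_*)\cdot(X-X_*)\,d\xi_*d\xi .
\]

Global regularity for \eqref{landau} is an open problem, so we work with renormalized solutions in the sense of \cite{V,AV}, keeping track of the defect measures.

\begin{definition}\label{def}
A \emph{renormalized solution} is a function $F\ge0$, with $\sqrt F(t,x,\cdot)\in H^1_{loc}$ for a.e.\ $(t,x)$, for which there are a nonnegative measure $\mathfrak m$ in $(t,x,\xi,z)$, $z>0$, and a positive semi-definite matrix of measures $\mathfrak p(t,dx)$ such that the following hold.
\begin{enumerate}[(i)]
\item $\mathcal H:=H(F_0)+\operatorname{ess\,sup}_t\{H(F(t))+\|\mathfrak p(t)\|\}+\int_0^\infty\!\!\int D\,dxdt+\|\mathfrak m\|<\infty$.
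\item $\pa_t\langle F,1\rangle+\dv_x\langle F,\xi\rangle=0$ and $\pa_t\langle F,\xi\rangle+\dv_x(\langle F,\xi\otimes\xi\rangle+\mathfrak p)=0$.
\item Let $\beta(\xi,z)$ be smooth, with $\beta_{zz}=0$ for small $z$ and $\beta_z=0$ for large $z$, locally uniformly in $\xi$. Then $\beta_zj$ and $j\cdot\nabla_\xi[\beta_z(\xi,F)]$ are locally integrable, and
\begin{equation}\label{ren}
(\pa_t+\xi\cdot\nabla_x)\beta(\xi,F)=\dv_\xi\big(\beta_z(\xi,F)j\big)-j\cdot\nabla_\xi[\beta_z(\xi,F)]-\int_0^\infty z\beta_{zz}(\xi,z)\,\mathfrak m(\cdot,dz).
\end{equation}
\end{enumerate}
The equations hold in the sense of distributions, with the initial values given by $F_0$.
\end{definition}

A classical solution obeying the $H$-theorem is such a solution, with $\mathfrak m=\mathfrak p=0$.

\begin{proposition}\label{exist}
For the kernel {\rm(S)}, and for {\rm(P)} with $\ga<0$, every $F_0$ with $H(F_0)<\infty$ gives rise to a global renormalized solution with $\mathcal H\le CH(F_0)$.
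\end{proposition}

Next we describe the waves. Let $\cs=\sqrt{5/3}$ be the sound speed. Let $\nu,\kappa>0$ be the viscosity and the heat conductivity, defined in \eqref{coef}, and let $\alpha=\frac23\nu+\frac2{15}\kappa$. With $G_\lambda=(4\pi\lambda t)^{-3/2}e^{-|x|^2/4\lambda t}$ and $g_t(y)=(4\pi\alpha t)^{-1/2}e^{-y^2/4\alpha t}$, set
\[
\mathsf H_0=-\frac{g_t'(|x|-\cs t)+g_t'(|x|+\cs t)}{4\pi|x|},\qquad
\mathsf H_1=\frac{g_t(|x|-\cs t)-g_t(|x|+\cs t)}{4\pi\cs|x|}.
\]
The wave with mass $\mathsf M$, momentum $\mathsf P$ and energy $\mathsf E$ is
\begin{equation}\label{profile}
\begin{gathered}
\mathcal W(t,x,\xi)=\Big(\varrho+u\cdot\xi+(\mathsf p-\varrho)\frac{|\xi|^2-3}2\Big)\mu,\\
\mathsf p=\tfrac23\mathsf E\,\mathsf H_0-\cs^2\,\mathsf P\cdot\nabla\mathsf H_1,\qquad
\varrho=\tfrac35\mathsf p+(\mathsf M-\tfrac25\mathsf E)\,G_{2\kappa/5},\\
u=-\tfrac23\mathsf E\,\nabla\mathsf H_1+\mathsf P\,G_\nu+\nabla(\mathsf P\cdot\nabla)\Delta^{-1}(\mathsf H_0-G_\nu).
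\end{gathered}
\end{equation}
It consists of Huygens waves of height $t^{-2}$ on $||x|-\cs t|\lesssim\sqrt t$, diffusion waves of height $t^{-3/2}$ on $|x|\lesssim\sqrt t$, and a Riesz wave of height $|x|^{-3}$ between them. All of them have $L^2_x$ norm of order $t^{-3/4}$ and vary on the scale $\sqrt t$. To observe a function $f(s,y)$ on this scale, we take $\Psi\in C_c^\infty(\R^{1+3})$ and put
\[
[f]_t(x)=\iint\Psi(\tau,y)\,f(t-\tau\sqrt t,\,x-y\sqrt t)\,dy\,d\tau .
\]

\begin{theorem}\label{main}
Let $F_0$ satisfy \eqref{data}, and let $F$ be any renormalized solution. Assume that the kernel is {\rm(S)}, or that it is {\rm(P)} and
\begin{equation}\label{hyp}
\int_0^\infty\!\!\int(a-R_0)_+\,dxdt<\infty\quad\text{for some }R_0>0.
\end{equation}
\begin{enumerate}
\item We have $F=\mu+h+F^s$, where $|h|\le Ce^{-|\xi|^2/4}$, $F^s\ge0$, and
\[
\int_0^\infty\!\!\iint h^2e^{|\xi|^2/8}\,d\xi dxdt\le C,\qquad \operatorname*{ess\,lim}_{t\to\infty}\iint\jx F^s(t)\,d\xi dx=0 .
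\]
The constant $C$ depends only on the kernel, on $\mathcal H$, and on the quantities in \eqref{data} and \eqref{hyp}.
\item Let $(\mathsf M,\mathsf P)=\iint(1,\xi)(F_0-\mu)\,d\xi dx$. There is $\mathsf E\in\R$ such that
\begin{equation}\label{conv}
\lim_{t\to\infty}t^{\frac32(1-\frac1p)}\Big\|\big[\langle F-\mu-\mathcal W,\psi\rangle\big]_t\Big\|_{L^p_x}=0
\end{equation}
for all $2\le p\le\infty$, all $\Psi\in C_c^\infty$, and all $\psi\in\mathcal P$ with $|\psi|\le C\jx$. If $F-\mu$ is replaced by $h$, then \eqref{conv} holds for all $\psi\in\mathcal P$.
\end{enumerate}
\end{theorem}

In particular the gas does not, in general, return to equilibrium in total variation.

\begin{corollary}\label{cor}
In Theorem \ref{main}, suppose $(\mathsf P,\mathsf E)\ne0$. Then there are $c,C>0$ such that, for all large $t$,
\[
\frac1{\sqrt t}\int_t^{t+\sqrt t}\!\!\iint_{||x|-\cs s|\le C\sqrt s}|F(s)-\mu|\,d\xi dxds\ \ge\ c\sqrt t .
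\]
\end{corollary}

\begin{remark}\label{rem}
(a) For the kernel (S), Proposition \ref{exist} and Theorem \ref{main} together are unconditional. For (P) we have not been able to remove \eqref{hyp}. When $\ga\le0$, bounded time intervals contribute a finite amount to \eqref{hyp} if $R_0$ is large, by \eqref{ent} below. So for $\ga\le-2$ it is enough that the mass density be bounded for large times. For $\ga\le0$ it is enough that the mass and energy densities be bounded for large times.

(b) Renormalized solutions are not known to conserve energy, which is why $\mathsf E$ is not specified. If the local energy conservation law holds and $\iint\jx^3(\sqrt F-\sqrt\mu)^2d\xi dx$ is bounded in time, then $\mathsf E=\frac12\iint|\xi|^2(F_0-\mu)\,d\xi dx$.

(c) The limit \eqref{conv} resolves the waves on any fixed fraction of their width. In contrast with the linear theory, we claim no pointwise bound on smaller scales.
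\end{remark}

\subsection{Review of previous works and significant points of the paper}
The wave pattern \eqref{profile} goes back to the work of Hoff and Zumbrun \cite{HZ} on small solutions of the compressible Navier--Stokes equations. Liu and Yu \cite{LY} found it in the Green's function of the hard sphere Boltzmann equation. Small nonlinear perturbations for other cut-off kernels are treated in \cite{LLWW,LWW}. The closest result for the Landau equation is the linear theorem of \cite{WW}. It rests on a spectral gap, and for this reason it leaves out $\ga<-2$. For the stability of the Maxwellian under small perturbations, see \cite{Guo,CM}.

For large data, the theory of DiPerna and Lions \cite{DL} was adapted to the Landau equation by Lions \cite{Lions}, Villani \cite{V}, and Alexandre and Villani \cite{AV}. Desvillettes and Villani \cite{DV} obtained rates of convergence in bounded domains, assuming uniform smoothness and lower bounds. Regularity cannot be taken for granted: smooth solutions blow up for $\ga\in(\sqrt3,2]$, see \cite{Bed}. For incompressible fluids, the decay and the asymptotic profiles of large weak solutions are classical \cite{Wi,FM}. We know of no such result for \eqref{landau}.

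The significant points of the paper are the following.
\begin{itemize}
\item The linear wave structure attracts solutions of any size. Only five numbers survive from the nonlinear stage of the evolution.
\item No spectral gap is used, so Coulomb interactions are included.
\item We do not show that the solution eventually becomes small or smooth. The entropy bound allows cold dense clumps and fast particles to be present at all times. We show instead that their total influence on the rest of the gas is finite.
\end{itemize}

\subsection{Method of proof and plan of the paper}
We truncate $F$ at a Gaussian level and obtain a regular part $\mu+h$ and a singular part $F^s$. The conservation laws for $h$ then have source terms. Such conservation defects are familiar from hydrodynamic limits \cite{BGL,GSR}, where a small parameter makes them vanish. Here there is no small parameter, and we must prove that they are integrable over all space and time.

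Where $F$ is close to $\mu$, the sources are bounded by the dissipation. The inequality behind this is in the spirit of Desvillettes \cite{De}. Where $F$ is dense, there is an alternative. If the singular part is thin in velocity, its collisions with the regular part produce a large amount of entropy. If it is not thin, its mass-momentum tensor has a large determinant. The compensated integrability of Serre \cite{Se} bounds this determinant by the very sources that we are estimating, and the resulting inequality closes.

Short waves are then controlled by velocity averaging, as in \cite{DLM}. For long waves we apply the Chapman--Enskog expansion to the test functions, which requires no regularity of the solution.

Section \ref{pre} introduces the decomposition and states the key lemmas. Section \ref{exch} estimates the sources, Section \ref{ls} proves the space-time bound, and Section \ref{wave} identifies the waves. The key lemmas are proved in Sections \ref{near} and \ref{dense}, and Proposition \ref{exist} in Section \ref{ex}.

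\section{Preliminaries}\label{pre}

Put $K=B+|\dv\Phi|+|\dv\dv\Phi|$, where $\dv\Phi=-2B(|z|)z/|z|^2$. For $\ga=-3$ the last term is the measure $8\pi\de_0$. In all other cases it is a locally integrable function bounded by $CB/|z|^2$. Hence
\begin{equation}\label{K}
\int K(\xi-\xi_*)e^{-|\xi|^2/8}d\xi\lesssim w(\xi_*),\qquad\text{and in case (S)}\quad K(\xi-\xi_*)\lesssim\jx^Cw(\xi_*).
\end{equation}

We fix the renormalization
\[
\ell(\xi,z)=\frac{\log(z/\mu)}{\jx^2},\qquad\beta(\xi,z)=\int_0^z\chi(8\ell(\xi,s))\,ds .
\]
The division by $\jx^2$ makes the cut-off slow enough for the energy source to be controlled. Define
\[
F^r=\beta(\xi,F),\quad h=F^r-\mu,\quad F^s=F-F^r,\quad E=\{\ell(\xi,F)>\tfrac1{10}\},\quad F^\flat=\min(F,\mu e^{\jx^2/3}).
\]
Then $F^r\lesssim e^{-|\xi|^2/4}$, $F^r\le F^\flat\lesssim e^{-|\xi|^2/6}$, $0\le F^s\le F\one_E$ and $|h|\le|F-\mu|$. We use the quantities
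\[
n^2=\int h^2e^{|\xi|^2/8}d\xi,\qquad d=\int_EwF\,d\xi,\qquad U=\langle h,\zeta\rangle,\quad\text{where }\zeta=\Big(1,\xi,\frac{|\xi|^2-3}{\sqrt6}\Big).
\]
If $0\le M\le\mu e^{\jx^2/16}$, then $\beta(\xi,M)=M$, so $F^r$ lies between $M$ and $F$. Moreover $F/M\ge e^{3/80}$ on $E$. Therefore
\begin{equation}\label{hell}
|F^r-M|\lesssim e^{-|\xi|^2/8}|\sqrt F-\sqrt M|,\qquad F\one_E\lesssim(\sqrt F-\sqrt M)^2 .
\end{equation}
Taking $M=\mu$, and using $\log(F/\mu)\ge\jx^2/10$ on $E$, we get
\begin{equation}\label{ent}
n\lesssim1,\qquad\int n^2dx+\iint\jx^2F\one_E\,d\xi dx\lesssim H(F).
\end{equation}

The interaction of the two parts is measured by
\[
Z=d\quad\text{in case (P)},\qquad Z=d\int e^{\jx}F^\flat d\xi\quad\text{in case (S)}.
\]
In both cases $Z\lesssim d$. By \eqref{K}, for every $N$,
\begin{equation}\label{Z}
\iint K\jx^NF^\flat\,(F\one_E)_*+\iint K\min(\jx,\langle\xi_*\rangle)^2F^\flat\one_E\,F_*\lesssim Z .
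\end{equation}
For the second integral, the part $\xi_*\in E$ is covered by the first one. If $\xi_*\notin E$, then $F_*=F_*^\flat$ and we exchange the variables.

In the next three lemmas $F\ge0$ depends on $\xi$ only, $\sqrt F\in H^1_{loc}$, and $D$, $a$, $\int\jx^2F$ are finite. We write $A=\Phi*F$ and $b=(\dv\Phi)*F$. Then $j=A\nabla F-bF$, and for every vector field $Y$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\int|j\cdot Y|\,d\xi\le\sqrt{2D}\,\Big(\int F\,AY\cdot Y\,d\xi\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{grad}
Let $0\le\theta(\xi,z)\le1$ be smooth, and let $\Theta=\int_0^z\theta(\xi,s)\,ds$. Then
\[
I_\theta:=\int\theta(\xi,F)\,F\,AX\cdot X\,d\xi\lesssim D+\iint K\,(\Theta+|\pa_\xi\Theta|)(\xi,F)\,F_* .
\]
\end{lemma}

\begin{proof}
By monotone convergence we may multiply $\theta$ by a cut-off in $\xi$. Then $I_\theta<\infty$, since $F\in L^3_{loc}$ and so $A$ is locally bounded. We have $\theta\nabla F=\nabla[\Theta(\xi,F)]-\pa_\xi\Theta$. An integration by parts gives
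\begin{equation}\label{Iid}
I_\theta=\int\theta\,j\cdot X-\int(\Theta\dv b+\pa_\xi\Theta\cdot b).
\end{equation}
By \eqref{CS} the first term is at most $\sqrt{2DI_\theta}$.
\end{proof}

The following two inequalities are the key lemmas of the paper. The first concerns states which are weakly close to $\mu$.

\begin{lemma}\label{good}
There are $\ep_0>0$ and finitely many $\phi_i\in C_c^\infty(\R^3)$ such that, if $D\le\ep_0$ and $|\langle h,\phi_i\rangle|\le\ep_0$ for all $i$, then
\[
d\lesssim D,\qquad n^2\lesssim|U|^2+D .
\]
\end{lemma}

The second holds for all states. It involves the $4\times4$ tensor $\mathbb T=\int(1,\xi)\otimes(1,\xi)F^sd\xi$.

\begin{lemma}\label{bad}
For the kernel {\rm(S)}, $\ Z\lesssim1+D+(\det\mathbb T)^{1/3}$.
\end{lemma}

It will be combined with the following result.

\begin{lemma}[Serre {\cite[Theorem 2.3]{Se}}]\label{serre}
Let $\mathbb B$ be a symmetric positive semi-definite $4\times4$ matrix of finite measures on $\R^4$, whose row-wise divergence is a finite measure. Then its absolutely continuous part satisfies
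\[
\int(\det\mathbb B_{ac})^{1/3}\le C\|\operatorname{Div}\mathbb B\|^{4/3}.
\]
\end{lemma}

The statement in \cite{Se} is for functions on a bounded convex set. The form above follows by mollification, a cut-off at infinity and Fatou's lemma.

Finally we need the linearized operator, acting on test functions. With $\sigma=\Phi*\mu$, it is
\[
L\varphi=L_0\varphi-\mathcal K\varphi,\qquad L_0\varphi=\mu^{-1}\dv(\mu\sigma\nabla\varphi),\qquad\mathcal K\varphi=(\dv\Phi)*(\mu\nabla\varphi)-\xi\cdot\Phi*(\mu\nabla\varphi).
\]
It is symmetric and nonpositive in $L^2(\mu\,d\xi)$. The components of $\zeta$ form an orthonormal basis of its kernel, and we denote by $\mathrm P_0$ the projection onto this kernel.

\begin{lemma}\label{corr}
If $\psi\in\mathcal P$ and $\mathrm P_0\psi=0$, there is a unique $\varphi=L^{-1}\psi\in\mathcal P$ with $L\varphi=\psi$ and $\mathrm P_0\varphi=0$.
\end{lemma}

In particular the following positive numbers are well defined:
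\begin{equation}\label{coef}
\nu=-\int\mu\,\xi_1\xi_2\,L^{-1}(\xi_1\xi_2)\,d\xi,\qquad\kappa=-\int\mu\,\mathsf q\,L^{-1}\mathsf q\,d\xi,\quad\text{where }\mathsf q=\tfrac12\xi_1(|\xi|^2-5).
\end{equation}

\section{Exchange between the regular and the singular parts}\label{exch}

In Sections \ref{exch}--\ref{wave}, $F$ is as in Theorem \ref{main}. Constants may depend on the quantities listed there, but never on time. Let $\bar{\mathfrak m}$ be the $(t,x)$-marginal of $\mathfrak m$, and introduce the measure
\[
\mathfrak s=(D+\sqrt{DZ}\,)\,dtdx+\bar{\mathfrak m}.
\]

\begin{proposition}\label{eqh}
The function $h$ satisfies the following equations.
\begin{enumerate}[(i)]
\item $(\pa_t+\xi\cdot\nabla_x)h=\dv_\xi(J_1+J_2)+\mathcal R$, where $\int|J_1|^2d\xi\lesssim D$ and $\int(|J_2|+\jx^2|\mathcal R|)\,d\xi\lesssim\mathfrak s$.
\item $\pa_tU+\dv_x\langle h,\xi\zeta\rangle=\mathcal S$, where $|\mathcal S|\lesssim\mathfrak s$.
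\item For $\varphi\in C_c^2$, we have $\pa_t\langle h,\varphi\rangle+\dv_x\langle h,\xi\varphi\rangle=\langle h,L\varphi\rangle+N_\varphi$, where $|N_\varphi|\lesssim\|\varphi\|_{C^2}(n^2+Z+\mathfrak s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $\vartheta=\chi(8\ell(\xi,F))$. By \eqref{ren}, the flux is $\vartheta j$ and
\[
\jx^2\mathcal R=-8\chi'(8\ell)\,j\cdot\big(X+(1-2\ell)\xi\big)-\int8\chi'(8\ell(\xi,z))\,\mathfrak m(\cdot,dz).
\]
Apply Lemma \ref{grad} with $\theta$ a function of $\ell$ which equals $1$ on $[\frac18,\frac14]$ and is supported in $[\frac1{10},\frac13]$. Then $\Theta+|\pa_\xi\Theta|\lesssim F^\flat\one_E$, so $I_\theta\lesssim D+Z$ by \eqref{Z}. Since $|S(\xi-\xi_*)\xi|\le\min(|\xi|,|\xi_*|)$, \eqref{Z} also gives $\int\theta F\,A\xi\cdot\xi\lesssim Z$. The bound on $\mathcal R$ now follows from \eqref{CS}.

Split $\vartheta j=J_1+J_2$ according to whether $\xi_*\notin E$ or $\xi_*\in E$ in the integral defining $j$. We have $\vartheta^2F\le F^\flat$, and $F^\flat\,(B*F^\flat)$ is bounded. The Cauchy--Schwarz inequality and \eqref{Z} then give $\int|J_1|^2\lesssim D$ and $\int|J_2|\lesssim\sqrt{DZ}$.

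(ii) In the same way $\int\jx^N\vartheta|j|\lesssim\sqrt{D(1+Z)}$, so we may test (i) with $\zeta$. Because $S\nabla\zeta=S\nabla\zeta_*$, symmetrization gives
\[
\int\vartheta j\cdot\nabla\zeta=\frac12\iint(\vartheta-\vartheta_*)FF_*\,\Phi\,(X-X_*)\cdot\nabla\zeta .
\]
By symmetry it is enough to consider $\vartheta>\vartheta_*$. There $F=F^\flat$ and $\xi_*\in E$. So the integral is $O(\sqrt{DZ})$ by \eqref{Z}.

(iii) We have $\vartheta j=A(\nabla F^r-\pa_\xi\beta)-\vartheta Fb$, and hence
\[
-\int\vartheta j\cdot\nabla\varphi=\mathcal Q(F^r,F)+\int\big[(\vartheta F-F^r)b+A\,\pa_\xi\beta\big]\cdot\nabla\varphi ,
\]
where $\mathcal Q(f,g)=\iint fg_*\,(\Phi:\nabla^2\varphi+2\dv\Phi\cdot\nabla\varphi)$. Both $\vartheta F-F^r$ and $\pa_\xi\beta$ are $O(F^\flat\one_E)$. By \eqref{Z}, the last integral and $\mathcal Q(F^r,F^s)$ are $O(\|\varphi\|_{C^2}Z)$. It remains to expand $\mathcal Q(\mu+h,\mu+h)$. We have $\mathcal Q(\mu,\mu)=0$, $\mathcal Q(h,\mu)+\mathcal Q(\mu,h)=\langle h,L\varphi\rangle$, and $|\mathcal Q(h,h)|\lesssim\|\varphi\|_{C^2}n^2$.
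\end{proof}

For $T>0$ let $Q_T=[0,T]\times\R^3$ and
\[
\mathcal Y=\mathcal Y(T)=\iint_{Q_T}n^2\,dxdt .
\]
This is finite by \eqref{ent}. Let $\Omega_b$ be the set of $(t,x)$ at which the smallness hypotheses of Lemma \ref{good} fail. Clearly $\one_{\Omega_b}\lesssim D+n^2$.

\begin{proposition}\label{budget}
For a.e.\ $T$,
\[
\iint_{Q_T}Z\lesssim1+\mathcal Y,\qquad\mathfrak s(Q_T)\lesssim(1+\mathcal Y)^{1/2}.
\]
Moreover $\int(n^2+Z)\,dx\le z_1(t)+z_2(t)$, with $\|z_1\|_{L^1(0,T)}\lesssim1$ and $\|z_2\|_{L^2(0,T)}\lesssim(1+\mathcal Y)^{1/2}$.
\end{proposition}

\begin{proof}
Put $\mathcal Z=\iint_{Q_T}Z$. Since $D$ and $\mathfrak m$ have finite total mass,
\begin{equation}\label{sZ}
\mathfrak s(Q_T)\lesssim1+\mathcal Z^{1/2}.
\end{equation}
Outside $\Omega_b$ we have $Z\lesssim D$, by Lemma \ref{good}.

In case (P), $Z\le a$, and so $Z\lesssim D+(a-R_0)_++n^2$ everywhere. All the claims follow, with $z_2=C\int n^2dx$, which is bounded by \eqref{ent}.

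In case (S), $\int Z\,dx$ is bounded by \eqref{ent}, so $\mathcal Z<\infty$. Subtract Proposition \ref{eqh}(ii) from Definition \ref{def}(ii). This shows that the divergence of
\[
\mathbb B=\one_{[0,T]}(t)\big(\mathbb T+\operatorname{diag}(0,\mathfrak p)\big)
\]
consists of the first four components of $-\mathcal S$, and of the traces $\langle F^s,(1,\xi)\rangle$ at $t=0$ and $t=T$. The traces are bounded in $L^1$ by \eqref{ent}. We use Lemma \ref{bad} on $\Omega_b$, and then Lemma \ref{serre} and \eqref{sZ}:
\[
\mathcal Z\lesssim1+|\Omega_b\cap Q_T|+\big(1+\mathfrak s(Q_T)\big)^{4/3}\lesssim1+\mathcal Y+\mathcal Z^{2/3}.
\]
Hence $\mathcal Z\lesssim1+\mathcal Y$. We take $z_1=0$ and the bounded function $z_2=\int(n^2+Z)\,dx$.
\end{proof}

\section{The long wave-short wave estimate}\label{ls}

In this section we bound $\mathcal Y(T)$ independently of $T$. Let $\Pi_\de$ be the Fourier multiplier $\chi(|\eta|/\de)$.

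\subsection{Short waves}

\begin{lemma}\label{short}
For $\varphi\in\mathcal P$ and $\de,\ep>0$,
\[
\|(1-\Pi_\de)\langle h,\varphi\rangle\|^2_{L^2(Q_T)}\le\ep\mathcal Y+C_{\varphi,\de,\ep}.
\]
\end{lemma}

\begin{proof}
The part of $\langle h,\varphi\rangle$ coming from $|\xi|\ge V$ is $O(e^{-cV^2}n)$. So we may assume that $\varphi$ has compact support. For any $\tau>0$, Proposition \ref{eqh}(i) gives
\[
h(t,x,\xi)=e^{-t/\tau}h_0(x-t\xi,\xi)+\int_0^te^{-s/\tau}\Big(\frac h\tau+\dv_\xi(J_1+J_2)+\mathcal R\Big)(t-s,x-s\xi,\xi)\,ds,
\]
where $h_0=\beta(\xi,F_0)-\mu$. We integrate against $\varphi$ and apply the dyadic projection $\Delta_N$ onto $|\eta|\sim N$, for $N=2^l\de$, $l\ge1$.

The first term is $O(\tau^{1/2})$ in $L^2(Q_T)$. The term $h/\tau$ is acted on by the space-time multiplier $(1+i\tau(\varpi+\eta\cdot\xi))^{-1}$, where $\varpi$ is dual to $t$. The square of its modulus has integral $O((\tau|\eta|)^{-1})$ over $\operatorname{supp}\varphi$. In the terms with $\dv_\xi$ we integrate by parts, which costs a factor $1+sN$. Thus $\Delta_N\langle h,\varphi\rangle=f_N+g_N$ on $Q_T$, with
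\[
\|f_N\|_{L^2}\lesssim\tau^{1/2}+(\tau N)^{-1/2}\mathcal Y^{1/2}+\tau(1+\tau N),\qquad\|g_N\|_{L^1}\lesssim\tau(1+\tau N)\,\mathfrak s(Q_T).
\]
Choose $\tau=\lambda N^{-3/4}$ and sum over $N$. By Proposition \ref{budget}, $(1-\Pi_\de)\langle h,\varphi\rangle=f+g$ with
\[
\|f\|_{L^2}^2\le C_\de\lambda^{-1}\mathcal Y+C_{\de,\lambda},\qquad\|g\|_{L^1}\le C_{\de,\lambda}(1+\mathcal Y)^{1/2}.
\]
Since $f+g$ is bounded, $|f+g|^2\lesssim|f|^2+|g|$. We conclude by taking $\lambda$ large.
\end{proof}

\subsection{Long waves}
Write $\eta=r\omega$ with $|\omega|=1$. Using Lemma \ref{corr}, define $5\times5$ matrices $\mathsf A,\mathsf B$ and correctors $\varphi_1,\varphi_2\in\mathcal P^5$ by
\begin{align*}
\mathrm P_0(\omega\cdot\xi\,\zeta)&=\mathsf A\zeta,&\varphi_1&=L^{-1}(\omega\cdot\xi\,\zeta-\mathsf A\zeta),\\
\mathrm P_0(\omega\cdot\xi\,\varphi_1)&=-\mathsf B\zeta,&\varphi_2&=L^{-1}(\omega\cdot\xi\,\varphi_1-\mathsf A\varphi_1+\mathsf B\zeta).
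\end{align*}
They depend polynomially on $\omega$. With $\mathbb A=ir\mathsf A+r^2\mathsf B$, direct substitution gives
\begin{equation}\label{CE}
(L-i\eta\cdot\xi+\mathbb A)(\zeta+ir\varphi_1-r^2\varphi_2)=O(r^3\jx^C),\qquad r\le1 .
\end{equation}

The matrix $\mathbb A$ is the symbol of the linearized Navier--Stokes--Fourier system. Indeed, by rotation invariance it equals $\nu r^2$ on the two momentum components orthogonal to $\omega$. On the components $(1,\omega\cdot\xi,\zeta_4)$, where $\zeta_4=(|\xi|^2-3)/\sqrt6$, we have
\[
\mathsf A=\begin{pmatrix}0&1&0\\1&0&\sqrt{2/3}\\0&\sqrt{2/3}&0\end{pmatrix},\qquad\mathsf B=\operatorname{diag}\big(0,\tfrac43\nu,\tfrac23\kappa\big).
\]
This block of $\mathsf A$ has the simple eigenvalues $\pm\cs$ and $0$. For small $r$ the corresponding eigenvalues of $\mathbb A$ are therefore $\pm i\cs r+\alpha r^2+O(r^3)$ and $\frac25\kappa r^2+O(r^3)$, and the projections are those of $\mathsf A$ up to $O(r)$. On the other hand,
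\[
\hat{\mathsf H}_0=e^{-\alpha r^2t}\cos(\cs rt),\qquad\hat{\mathsf H}_1=e^{-\alpha r^2t}\frac{\sin(\cs rt)}{\cs r}.
\]
Let $U_\infty=(\mathsf M,\mathsf P,(2\mathsf E-3\mathsf M)/\sqrt6)$. Comparing with \eqref{profile}, we find for small $r$
\begin{equation}\label{NS}
|e^{-t\mathbb A}|\lesssim e^{-cr^2t},\qquad\big|e^{-t\mathbb A}U_\infty-\langle\hat{\mathcal W}(t,\eta),\zeta\rangle\big|\lesssim r|U_\infty| .
\end{equation}

Proposition \ref{eqh}(iii) does not allow growing test functions. For $\varphi\in\mathcal P$ we therefore put $\varphi^V=\chi(|\xi|/V)\varphi$. Then $\|\varphi^V\|_{C^2}\lesssim V^C$. Let $\tilde n(t,\eta)^2=\int|\hat h|^2e^{|\xi|^2/8}d\xi$, so that $\iint_{Q_T}\tilde n^2\,d\eta dt=(2\pi)^3\mathcal Y$. The formula for $L$ shows that
\begin{equation}\label{trunc}
\int|\hat h|\big(\jx|\varphi-\varphi^V|+|L(\varphi-\varphi^V)|\big)d\xi\lesssim e^{-cV^2}\tilde n .
\end{equation}
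Let $V$ be a small negative power of $r$, so that $V^C\le r^{-1/4}$, and set
\[
W(t,\eta)=\langle\hat h,\ \zeta+ir\varphi_1^V-r^2\varphi_2^V\rangle .
\]
The Fourier transform of Proposition \ref{eqh}(iii) holds, for a.e.\ $\eta$, for all $\varphi$ simultaneously, by separability. Together with part (ii), \eqref{CE} and \eqref{trunc}, it gives
\begin{equation}\label{W}
\begin{gathered}
W(t)=e^{-t\mathbb A}W(0)+\int_{[0,t]}e^{-(t-s)\mathbb A}\big(\hat{\mathcal S}+e_1+e_2\big)(ds),\\
|e_1|\lesssim r^{3/4}\big((z_1+z_2)\,ds+\mathfrak s(ds,\R^3)\big),\qquad|e_2|\lesssim r^3\tilde n\,ds,\\
|W-\hat U|\lesssim r\tilde n,\qquad|W(0)-\langle\hat h_0,\zeta\rangle|\lesssim r^{3/4}.
\end{gathered}
\end{equation}
Here we have used $\jx^2h_0\in L^1$, which also shows that $W(0)$ is bounded.

\begin{lemma}\label{long}
For small $\de$, $\ \|\Pi_\de U\|^2_{L^2(Q_T)}\lesssim\de^{1/2}(1+\mathcal Y)$.
\end{lemma}

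\begin{proof}
The kernel $e^{-cr^2t}$ has norm $O(r^{-1})$ in $L^2_t$ and $O(r^{-2})$ in $L^1_t$. We use the first bound for $W(0)$, $\hat{\mathcal S}$, $z_1$ and $\mathfrak s$, and the second for $z_2$ and $e_2$. By Proposition \ref{budget},
\[
\|\hat U(\cdot,\eta)\|_{L^2(0,T)}\lesssim r^{-5/4}(1+\mathcal Y)^{1/2}+r\|\tilde n(\cdot,\eta)\|_{L^2(0,T)} .
\]
Square this and integrate over $r\le2\de$.
\end{proof}

\subsection{Conclusion}

\begin{proposition}\label{global}
$\displaystyle\int_0^\infty\!\!\int(n^2+Z)\,dxdt+\mathfrak s([0,\infty)\times\R^3)\le C$.
\end{proposition}

\begin{proof}
By \eqref{ent} and Bernstein's inequality, $|\Pi_\de\langle h,\phi_i\rangle|\lesssim\de^{3/2}$. This is less than $\ep_0/2$ for small $\de$, and then
\[
\one_{\Omega_b}\lesssim D+\sum_i|(1-\Pi_\de)\langle h,\phi_i\rangle|^2 .
\]
Lemma \ref{good} and $n\lesssim1$ give $n^2\lesssim|U|^2+D+\one_{\Omega_b}$. By Lemmas \ref{short} and \ref{long},
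\[
\mathcal Y\le C(\de^{1/2}+\ep)\mathcal Y+C_{\de,\ep},
\]
with $C$ independent of $\de$, $\ep$ and $T$. Choose $\de$ and $\ep$ small, let $T\to\infty$, and apply Proposition \ref{budget}.
\end{proof}

\section{The wave structure}\label{wave}

By Proposition \ref{global}, $\mathcal S$ is a finite measure on $[0,\infty)\times\R^3$. Define
\begin{equation}\label{Uinf}
U_\infty=\iint h_0\,\zeta\,d\xi dx+\mathcal S([0,\infty)\times\R^3).
\end{equation}

\subsection{The singular part}
Integrate in $x$ the balance laws for $F^s$ used in Proposition \ref{budget}. They hold for both kernels, and their fluxes have bounded mass by \eqref{ent}. For a.e.\ $t$ we obtain
\begin{equation}\label{bal}
\iint F^s(t)\,\zeta_i=\iint F^s_0\,\zeta_i-\mathcal S_i([0,t]\times\R^3),\qquad i=0,1,2,3.
\end{equation}
So the mass of $F^s$ has an essential limit as $t\to\infty$.

On $E\cap\{|\xi|\le R\}$ we have $h\ge c_R>0$. Separate the regions $|\xi|>R$ and $F>\Lambda\mu$ from the rest, and use the entropy bound in these two regions. This gives
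\[
\iint F^s(t)\lesssim R^{-2}+(\log\Lambda)^{-1}+C_R\Lambda\int n^2(t)\,dx .
\]
The last integral is integrable in time, so the limit of the mass is zero. By \eqref{ent} and the Cauchy--Schwarz inequality, $\iint\jx F^s(t)\to0$ as well. Together with Proposition \ref{global}, this proves part (1) of Theorem \ref{main}.

By \eqref{bal}, the first four components of $U_\infty$ are $(\mathsf M,\mathsf P)$. The fifth defines $\mathsf E$. Under the assumptions of Remark \ref{rem}(b), $\iint\jx^3F^s$ is bounded, by \eqref{hell}. Then \eqref{bal} holds for $i=4$ too, and $\iint\jx^2F^s\to0$. This identifies $\mathsf E$ as stated there.

\subsection{Proof of the convergence}
If $|\psi|\lesssim\jx$, Young's inequality and part (1) show that $F^s$ does not contribute to \eqref{conv}. It remains to treat $h$, with any $\psi\in\mathcal P$.

The Fourier transform of $[f]_t$ is
\[
t^{-1/2}\int_{I_t}\hat\Psi\Big(\frac{t-s}{\sqrt t},\sqrt t\,\eta\Big)\hat f(s,\eta)\,ds,\qquad I_t=\{|s-t|\le C\sqrt t\}.
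\]
The function $\hat\Psi$ and its time derivative decay rapidly in $\sqrt t\,\eta$. Since $\langle h-\mathcal W,\psi\rangle$ is bounded in $L^2_x$ for $s\ge1$, the frequencies $r\ge t^{-0.45}$ contribute $O(t^{-10})$. For $r\le t^{-0.45}$ we claim that
\begin{equation}\label{claim}
\Big|\widehat{[\langle h-\mathcal W,\psi\rangle]_t}(\eta)\Big|\lesssim(1+\sqrt t\,r)^{-4}\big(o(1)+k_t(\eta)\big),
\end{equation}
where $o(1)$ is uniform in $\eta$ and
\[
k_t(\eta)=t^{-3/4}\|\tilde n(\cdot,\eta)\|_{L^2(I_t)}+t^{-1}\|\tilde n(\cdot,\eta)\|_{L^2(0,\infty)} .
\]
By Proposition \ref{global}, $\|k_t\|_{L^2}=o(t^{-3/4})$. So the right side of \eqref{claim} is $o(t^{-3/4})$ in $L^2_\eta$ and $o(t^{-3/2})$ in $L^1_\eta$. This gives \eqref{conv} for $p=2$ and $p=\infty$, and then for all $p$ by interpolation. To prove \eqref{claim}, write $\psi=\mathrm P_0\psi+L\varphi$ with $\varphi\in\mathcal P$.

\smallskip
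\noindent\emph{Step 1: the fluid part.} We use \eqref{W} at times $s\in I_t$. The function $z_2$ is now integrable on $(0,\infty)$, so $e_1$ has total mass $O(r^{3/4})=o(1)$. The term $e_2$ contributes $O(r^2\|\tilde n\|_{L^2(0,\infty)})$.

The measure $\mathcal S$ has arbitrarily small mass outside a large compact set of $(s',x)$. On a compact set, $e^{s'\mathbb A}e^{-ix\cdot\eta}$ tends uniformly to the identity as $r\to0$. The same applies to $h_0$. By \eqref{Uinf} and \eqref{NS},
\[
\hat U(s,\eta)=\langle\hat{\mathcal W}(s,\eta),\zeta\rangle+o(1)+O\big(r^2\|\tilde n(\cdot,\eta)\|_{L^2(0,\infty)}+r\tilde n(s,\eta)\big).
\]
The average of $\tilde n$ over $I_t$ is $O(t^{-1/4}\|\tilde n\|_{L^2(I_t)})$, and powers of $\sqrt t\,r$ are absorbed by $\hat\Psi$. This proves \eqref{claim} for $\mathrm P_0\psi$.

\smallskip
\noindent\emph{Step 2: the non-fluid part.} We have $\langle\mathcal W,L\varphi\rangle=0$. Let $V$ be a small power of $t$, with $V^C\le t^{1/4}$. By Proposition \ref{eqh}(iii) and \eqref{trunc},
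\[
\langle\hat h,L\varphi\rangle=\pa_s\langle\hat h,\varphi^V\rangle-\hat N_{\varphi^V}+O\big((r+t^{-1})\tilde n\big).
\]
We move the time derivative onto $\hat\Psi$, which gains a factor $t^{-1/2}$. Then the first and the last terms contribute $O(k_t)$. The measure $N_{\varphi^V}$ has total mass $O(t^{1/4})$, so it contributes $O(t^{-1/4})$. This proves \eqref{claim} and completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cor}}
Choose a radial $\psi\in C_c^\infty$ with $\int\mu\psi=\frac12\int(|\xi|^2-3)\mu\psi=1$. Then $\langle\mathcal W,\psi\rangle=\mathsf p$. Choose $\Psi\ge0$, not identically zero, supported in $\{-1<\tau<0\}$. At $x=(\cs t+z\sqrt t)\omega$, $|\omega|=1$, formula \eqref{profile} gives
\[
t^2[\mathsf p]_t\longrightarrow-\frac{\frac23\mathsf E+\cs\,\mathsf P\cdot\omega}{4\pi\cs}\iint\Psi(\tau,y)\,g_1'(z-\omega\cdot y+\cs\tau)\,dyd\tau ,
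\]
uniformly for bounded $z$. The limit is not identically zero. So the $L^1$ norm of $[\mathsf p]_t$ on a suitable shell $|z|\le C$ is at least $c\sqrt t$. The shell has volume $O(t^{5/2})$. By \eqref{conv} with $p=2$, the function $[\langle F-\mu,\psi\rangle-\mathsf p]_t$ is $o(\sqrt t)$ in $L^1$ there. The corollary follows. \qed

\section{States near equilibrium (Proof of Lemmas \ref{good} and \ref{corr})}\label{near}

We start with two inequalities. Let $\mathcal O_1,\mathcal O_2,\mathcal O_3$ be the balls of radius $\frac1{10}$ centered at the three coordinate unit vectors.

\begin{lemma}\label{three}
Suppose $\int_{\mathcal O_i}F\ge c_0>0$ for $i=1,2,3$. Let $X$ be any measurable vector field, and define $D$ from $F$ and $X$ as before. Then there is $P=v\cdot\xi-\frac\lambda2|\xi|^2$ such that, for all $0\le f\le F$,
\[
\int fw\jx^{-2}|X-\nabla P|^2d\xi\le C(c_0)\,D\Big(1+\int wf\,d\xi\Big).
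\]
\end{lemma}

\begin{proof}
Average over $(\xi_1,\xi_2,\xi_3)\in\mathcal O_1\times\mathcal O_2\times\mathcal O_3$ with weight $F\otimes F\otimes F$. We find points $\xi_i$ such that, with $X_i=X(\xi_i)$,
\[
\sum_i\int FB(|\xi-\xi_i|)\,|S(\xi-\xi_i)(X-X_i)|^2d\xi+\sum_{i<k}|S(\xi_i-\xi_k)(X_i-X_k)|^2\lesssim D .
\]
The second sum vanishes exactly when $X_i=v-\lambda\xi_i$ for some $v$ and $\lambda$, because the points are not collinear. They stay uniformly away from collinearity, so we can choose $P$ with $|X_i-\nabla P(\xi_i)|^2\lesssim D$.

Put $Y=X-\nabla P$. Since $S(\xi-\xi_i)(\nabla P(\xi)-\nabla P(\xi_i))=0$, the first sum gives
\[
\sum_i\int_{|\xi-\xi_i|\ge1/10}fw\jx^{-2}|(\xi-\xi_i)\times Y|^2d\xi\lesssim D\Big(1+\int wf\Big).
\]
If all three terms are present at $\xi$, their differences control $(\xi_i-\xi_k)\times Y$, and hence $|Y|$. Otherwise $\xi$ is close to one of the points, and the other two vectors $\xi-\xi_i$ are uniformly independent.
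\end{proof}

The second is a weighted Poincar\'e inequality. If $(v,\lambda)$ is close to $(0,1)$ and $g\in H^1_{loc}$, then
\begin{equation}\label{poin}
\int w(g-\bar g)^2e^P\lesssim\int w\jx^{-2}|\nabla g|^2e^P ,
\end{equation}
where $\bar g$ is the mean of $g$ over a large fixed ball. Indeed,
\[
-\dv(\xi w\jx^{-2}e^P)\ge(\tfrac12w-C\one_{|\xi|\le C})e^P .
\]
Multiply by $(g-\bar g)^2$ and integrate by parts over a ball whose radius tends to infinity. The boundary term has a favorable sign. The term on $\{|\xi|\le C\}$ is handled by the usual Poincar\'e inequality.

\begin{proof}[Proof of Lemma \ref{good}]
If the lemma were false, there would be $F_k$ with $D_k\to0$ and $h_k\rightharpoonup0$, for which one of the two inequalities fails with constant $k$. We pass to subsequences freely. Since $F_k\ge F_k^r\rightharpoonup\mu$, Lemma \ref{three} applies and gives $P_k$.

\smallskip
\noindent\emph{Step 1: $F_k\to\mu$ a.e.\ and $(v_k,\lambda_k)\to(0,1)$.} Let $\Gamma_k=F_k/(1+F_k)$. Lemma \ref{three} with $f=\Gamma_k\one_{|\xi|\le R}$ gives
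\begin{equation}\label{Gam}
\nabla\Gamma_k=\Gamma_k(1-\Gamma_k)\nabla P_k+o(1)\quad\text{in }L^2_{loc}.
\end{equation}
Put $N_k=1+|v_k|+|\lambda_k|$. If $N_k$ is bounded, then $\Gamma_k$ is bounded in $H^1_{loc}$ and converges a.e.

If $N_k\to\infty$, then $\nabla P_k/N_k$ converges to an affine field with at most one zero. Test \eqref{Gam} with $\phi\nabla P_k/N_k$, where $0\le\phi\in C_c^\infty$. We see that $N_k\Gamma_k(1-\Gamma_k)$ is locally bounded in $L^1$ away from that zero. So $\Gamma_k$ is locally bounded in $W^{1,1}$ there, and it converges a.e.\ to a function with values in $\{0,1\}$.

In both cases $F_k$ converges a.e.\ in $[0,\infty]$. Since $h_k\rightharpoonup0$, the limit must be $\mu$. This excludes the second case. Passing to the limit in \eqref{Gam} gives $\nabla P_k\to-\xi$.

\smallskip
\noindent\emph{Step 2: conclusion.} Apply \eqref{poin} to $g=\sqrt{F_k}\,e^{-P_k/2}$, and Lemma \ref{three} with $f=F_k$. We obtain Maxwellians $M_k=c_ke^{P_k}$ with
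\[
\Xi_k:=\int w(\sqrt{F_k}-\sqrt{M_k})^2\lesssim D_k(1+a_k)\lesssim D_k(1+c_k+\Xi_k).
\]
Hence $\Xi_k\lesssim D_k(1+c_k)$. If $c_k\to\infty$, then $F_k/c_k$ would converge in measure to $e^{-|\xi|^2/2}$, contradicting Step 1. So $c_k$ is bounded, $\Xi_k\lesssim D_k$, and the parameters of $M_k$ converge to those of $\mu$.

For large $k$, \eqref{hell} now applies with $M=M_k$. It gives $d_k\lesssim D_k$ and $\|F_k^r-M_k\|^2\lesssim D_k$, in the norm which defines $n$. Near $\mu$, the five moments are smooth coordinates on the Maxwellians. Thus
\[
\|M_k-\mu\|\lesssim|\langle M_k-\mu,\zeta\rangle|\lesssim|U_k|+\sqrt{D_k}.
\]
Both inequalities of the lemma therefore hold with a fixed constant, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{corr}]
The Dirichlet form of $-L$ is
\[
\mathcal E(\varphi)=\frac12\iint\mu\mu_*\,\Phi\,(\nabla\varphi-\nabla\varphi_*)\cdot(\nabla\varphi-\nabla\varphi_*).
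\]
Use Lemma \ref{three} with $F=f=\mu$ and $X=\nabla\varphi$, and then \eqref{poin}. After subtracting a collision invariant from $\varphi$, we get
\begin{equation}\label{coer}
\int\mu w\,(\varphi^2+\jx^{-2}|\nabla\varphi|^2)\lesssim\mathcal E(\varphi).
\end{equation}
This gives uniqueness. By the Riesz theorem it also gives a weak solution of $L_0\varphi=\psi+\mathcal K\varphi$ for which the left side of \eqref{coer} is finite.

The matrix $\sigma$, its derivatives and its inverse are polynomially bounded. So interior elliptic estimates on balls of radius $\jx^{-C}$ hold with polynomially growing constants. The kernels in $\mathcal K$ are $O(|z|^{-2})$ near the origin. By \eqref{coer} and the Hardy--Littlewood--Sobolev inequality, the local $L^6$ norms of $\mathcal K\varphi$ grow polynomially. The $W^{2,6}$ estimate then gives $|\nabla\varphi|\lesssim\jx^C\mu^{-1/2}$. It follows that the local $C^{1/2}$ norms of $\mathcal K\varphi$ grow polynomially. By the Schauder estimate, it only remains to bound $|\varphi|$ by a polynomial.

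We have $\sigma\xi=\lambda_1\xi$, where
\[
\lambda_1=\int\frac{B(|z|)}{|z|^2}\Big|\frac\xi{|\xi|}\times z\Big|^2\mu(\xi-z)\,dz\ \approx\ w\jx^{-2},\qquad|\pa_{|\xi|}\lambda_1|\lesssim\lambda_1 .
\]
Hence $L_0\jx^q\le-c\lambda_1\jx^q$ outside a ball depending on $q$. For large $q$ and $C$, the function $f=(\pm\varphi-C\jx^q)_+$ vanishes on that ball and satisfies $L_0f\ge0$ where it is positive. Test with $\mu f\chi^2(|\xi|/R)$. This gives
\[
\int_{|\xi|\le R}\mu\,\sigma\nabla f\cdot\nabla f\lesssim R^{-2}\int\mu\lambda_1f^2\longrightarrow0 .
\]
So $f=0$, that is, $|\varphi|\le C\jx^q$.
\end{proof}

\section{Dense states (Proof of Lemma \ref{bad})}\label{dense}

We use \eqref{K} and the following properties of the kernel (S):
\[
B(r)\approx r^3\quad(r\le1),\qquad r^{-1}\lesssim B(r)\lesssim r^{-4/5}\quad(r\ge1).
\]
Put $\mathcal T=(\det\mathbb T)^{1/3}$. Since $Z\lesssim a$, we may assume that $a$ is large and that $\mathcal T\le a$. Set
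\[
\de=\tfrac1{100},\qquad\Lambda=3\log a,\qquad G=\int e^{-\jx}\min(F,1)\,d\xi .
\]
Splitting the integral of $e^{\jx}F^\flat$ at $|\xi|=4\sqrt{\log a}$, we get $Z\lesssim1+a^{1+\de/2}G$. So it is enough to prove
\begin{equation}\label{goal}
aG\lesssim a^{-\de/2}(1+D+\mathcal T).
\end{equation}

\noindent\emph{Step 1: much of the mass lies in a box of small volume.} Let $m(r)=\int_{|\xi|\le r}F$. Choose $R\ge\Lambda$ which maximizes $m(r)r^{-3/4}$ on $[\Lambda,\infty)$, and put $m=m(R)$. Summing $w\lesssim\jx^{-4/5}$ over dyadic shells, we find
\begin{equation}\label{m}
m\gtrsim aR^{3/4}/\Lambda,\qquad m(3R)\le3m .
\end{equation}
The mass of $F^r$ is bounded, so $F^s\one_{|\xi|\le R}$ has mass at least $\frac9{10}m$. Let $s_1^2\le s_2^2\le s_3^2$ be the eigenvalues of its covariance matrix. Then $\det\mathbb T\gtrsim m^4(s_1s_2s_3)^2$. Let $\mathcal B$ be the box centered at its mean, with half-sides $4s_i$ along the eigenvectors. By Chebyshev's inequality,
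\begin{equation}\label{box}
\int_{\mathcal B\cap\{|\xi|\le R\}}F\ge\frac m2,\qquad|\mathcal B|\lesssim\mathcal T^{3/2}m^{-2}\lesssim a^{-2/5}R^{-3/2}.
\end{equation}

\noindent\emph{Step 2: the Fisher information is large.} Define
\[
\mathcal J(\xi)=\int\Phi(\xi-\xi_*)\nabla\sqrt{F_*}\cdot\nabla\sqrt{F_*}\,d\xi_* .
\]
Only derivatives tangent to the spheres $\Sigma_r=\{|\xi_*-\xi|=r\}$ occur in $\mathcal J$.

A slab of width $8s_1$ meets $\Sigma_r$ in area $O(rs_1)$. By convexity, the area of $\Sigma_r\cap\mathcal B$ is also at most that of $\pa\mathcal B$, which is $O(s_2s_3)$. Hence $|\Sigma_r\cap\mathcal B|\lesssim(r|\mathcal B|)^{1/2}$. Ladyzhenskaya's inequality on $\Sigma_r$ reads $\|f\|_4^2\lesssim\|f\|_2(\|\nabla f\|_2+r^{-1}\|f\|_2)$. With H\"older's inequality it gives
\begin{equation}\label{lady}
\int_{\Sigma_r\cap\mathcal B}F\le\frac1{20}\int_{\Sigma_r}F+C(r|\mathcal B|)^{1/2}\int_{\Sigma_r}|S\nabla\sqrt F|^2 ,
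\end{equation}
whenever $|\mathcal B|/r^3$ is small. By \eqref{box}, this is the case for
\[
r\ge r_0:=a^{2\de/5}|\mathcal B|^{1/5},
\]
and moreover $r_0<1$.

Let $\mathcal X$ be the set of $|\xi|\le\Lambda$ such that the ball of radius $r_0$ about $\xi$ carries mass at least $m/10$. By Fubini's theorem and \eqref{m}, $|\mathcal X|\lesssim r_0^3$. By \eqref{m} and \eqref{box}, $a|\mathcal B|^{1/2}\lesssim\Lambda\mathcal T^{3/4}$ and $|\mathcal B|^{1/10}\lesssim a^{-1/25}$. Therefore
\begin{equation}\label{exc}
a|\mathcal X|\lesssim a^{6\de/5}\,|\mathcal B|^{1/10}\cdot a|\mathcal B|^{1/2}\lesssim a^{-\de}(1+\mathcal T).
\end{equation}
Now let $|\xi|\le\Lambda$ and $\xi\notin\mathcal X$. Integrating \eqref{lady} over $r_0\le r\le2R$, we get
\[
\frac m2-\frac m{10}\le\frac{3m}{20}+C\mathcal J(\xi)\sup_{r_0\le r\le2R}\frac{(r|\mathcal B|)^{1/2}}{B(r)} .
\]
The supremum is $O(|\mathcal B|^{1/2}(r_0^{-5/2}+R^{3/2}))=O(a^{-\de}R^{3/4})$. By \eqref{m},
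\begin{equation}\label{J}
\mathcal J(\xi)\gtrsim a^{1+\de}/\Lambda .
\end{equation}

\noindent\emph{Step 3: conclusion.} Apply Lemma \ref{grad} with
\[
\theta(\xi,z)=\frac{e^{-\jx}}{(1+z)(1+z/a^3)} .
\]
Then $\Theta+|\pa_\xi\Theta|\lesssim\Lambda e^{-\jx}\min(z,1)$. Using \eqref{K} and splitting at $|\xi|=\Lambda$, we obtain $I_\theta\lesssim1+D+\Lambda^CaG$. Writing $X_*=X-(X-X_*)$ gives
\[
4\int\theta F\mathcal J\,d\xi=\iint\theta FF_*\,\Phi X_*\cdot X_*\le2I_\theta+4D\lesssim1+D+\Lambda^CaG .
\]
Where $F\le a^3$ we have $\theta F\gtrsim e^{-\jx}\min(F,1)$. The regions $F>a^3$ and $|\xi|>\Lambda$ contribute $O(a^{-2})$ to $G$. Combining these facts with \eqref{exc} and \eqref{J}, we arrive at
\[
aG\lesssim\Lambda a^{-\de}(1+D+\Lambda^CaG)+a^{-\de}(1+\mathcal T).
\]
For large $a$ the term $aG$ on the right can be absorbed, and \eqref{goal} follows. \qed

\section{Existence (Proof of Proposition \ref{exist})}\label{ex}

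We follow the scheme of \cite{Lions,V}, with the momentum defect of \cite{LM}. The additional point is the bound on $\mathfrak m$. Put $H_0=H(F_0)$.

\smallskip
\noindent\emph{Step 1: approximation.} Let $\Phi_k(z)=\chi(|z|/k)(1-\chi(k|z|))\Phi(z)$. On the torus with cell $[-k,k]^3$, consider
\[
\pa_tF+\xi\cdot\nabla_xF=\ep_k\dv_\xi(A_k\nabla F-b_kF)+k^{-1}\dv_\xi(\nabla F+\xi F),\qquad F|_{t=0}=\min(F_0,k\mu).
\]
Here $A_k$ and $b_k$ are formed with $\Phi_k$, $\rho=\int F\,d\xi$, and $\ep_k=(1+\rho/k)^{-1}$.

Freeze $\ep_kA_k$ and $\ep_kb_k$ at an arbitrary nonnegative function. They and all their $\xi$-derivatives are bounded in terms of $k$ alone. The resulting linear Fokker--Planck equation has a unique solution with $0\le F\le C_ke^{C_kt-\jx}$ and $\nabla_\xi F\in L^2$ on bounded time intervals. These solutions lie in a compact subset of $L^1$, by the hypoelliptic estimate of \cite{Bo}. Schauder's theorem therefore gives a solution $F_k$.

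It conserves mass locally, and momentum up to a friction term $O(1/k)$. The chain rule gives
\begin{equation}\label{entk}
H(F_k(t))+\int_0^t\!\!\int\Big(\ep_kD_k+k^{-1}\int F_k|X_k+\xi|^2d\xi\Big)dxds\le H_0 .
\end{equation}

\noindent\emph{Step 2: compactness.} Along a subsequence, $F_k\rightharpoonup F$ in $L^1_{loc}$. Lemma \ref{grad} and the first bound in \eqref{K} hold uniformly for $\Phi_k$. So for $\beta$ as in Definition \ref{def}, $(\pa_t+\xi\cdot\nabla_x)\beta(\xi,F_k)$ is locally bounded in $L^1+\dv_\xi L^1$. After localization, the dyadic bounds in the proof of Lemma \ref{short} show that the velocity averages of $\beta(\xi,F_k)$ are compact. By equi-integrability, the velocity averages of $F_k$ converge in $L^1_{loc}$, and a.e.\ along a subsequence. In particular $\ep_k\to1$ a.e.

Fix $R$. By Egorov's theorem, $\{\rho>0\}$ is exhausted by bounded sets $\Omega$ on which $\rho_k\le C$ and $\Phi_l*F_k\ge cI$ for $|\xi|\le R$, for some fixed $l$ and all large $k$. Lemma \ref{grad}, with the smooth kernel $\Phi_l\le\Phi_k$ and $\theta=1$, bounds $\sqrt{F_k}$ in $L^2(\Omega;H^1(|\xi|\le R))$. Together with the convergence of averages, this gives strong convergence on $\Omega$. On $\{\rho=0\}$ strong convergence follows from positivity.

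Thus $F_k\to F$ in $L^1_{loc}(dtdx;L^1(\jx^sd\xi))$ for $s<2$, and $\sqrt F\in H^1_{loc}$ for a.e.\ $(t,x)$. The weak limit of $\langle F_k-F,\xi\otimes\xi\rangle$ comes from large velocities only. It is therefore a positive semi-definite measure $\mathfrak p$, and $\|\mathfrak p(t)\|\lesssim H_0$ by \eqref{ent}. This gives Definition \ref{def}(ii).

\smallskip
\noindent\emph{Step 3: the defect measure.} Put
\[
q_k=(\ep_kF_kF_{k*})^{1/2}\,\Phi_k^{1/2}(X_k-X_{k*}).
\]
Then $\|q_k\|_{L^2}^2\le2H_0$, and on $\{\rho>0\}$ the sequence $q_k$ converges weakly to the corresponding expression $q$ for $F$. Hence $\iint D\le H_0$. Also $H(F(t))\le H_0$, by Fatou's lemma.

The flux is $j_k=\int(\ep_kF_kF_{k*})^{1/2}\Phi_k^{1/2}q_k\,d\xi_*$. After multiplication by $\beta_z$ or $\pa_\xi\beta_z$, the factor in front of $q_k$ converges strongly in $L^2$, locally in $(t,x,\xi)$, because $B(r)\lesssim r^s$ at infinity for some $s<2$. So all terms of the renormalized equation converge, except possibly $\theta j_k\cdot X_k$ and $k^{-1}\theta F_k|X_k|^2$, where $\theta$ is $z\beta_{zz}$ times the test function.

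Let $\theta(t,x,\xi,z)$ be smooth, with compact support in $z>0$. We use the identity \eqref{Iid}, multiplied by $\ep_k$ and integrated in $(t,x)$, and call its left side $I^k_\theta$. Its last term converges, since $b_k$ and $\dv b_k$ converge in $L^1_{loc}$. Along a subsequence, the positive functionals
\[
\theta\mapsto I_\theta^k+k^{-1}\iiint\theta F_k|X_k|^2
\]
converge to a measure. By lower semicontinuity it has the form $I_\theta+\int\theta\,d\mathfrak m$ with $\mathfrak m\ge0$. This proves \eqref{ren}.

Finally let $0\le\theta\le1$, and write $\theta_k$ for its value at $z=F_k$. Put $p_k=(\theta_k\ep_kF_kF_{k*})^{1/2}\Phi_k^{1/2}X_k$, so that $I^k_\theta=\|p_k\|^2$, and define $p$ in the same way from $F$. Then $p_k\rightharpoonup p$ on $\{\rho>0\}$, and $p$ vanishes elsewhere. Subtracting the identities \eqref{Iid} for $F_k$ and for $F$, we get
\[
\lim\|p_k-p\|^2=\lim I_\theta^k-I_\theta=\lim\big(\theta_k^{1/2}q_k,\ p_k-p\big)_{L^2}\le\sqrt{2H_0}\,\lim\|p_k-p\| .
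\]
So $\lim I^k_\theta-I_\theta\le2H_0$. By \eqref{entk}, the Fokker--Planck term adds at most $2H_0$. Hence $\|\mathfrak m\|\le4H_0$. \qed

\begin{thebibliography}{99}
\bibitem{AV} R. Alexandre and C. Villani, On the Landau approximation in plasma physics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 61--95.
\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, Fluid dynamic limits of kinetic equations II, Comm. Pure Appl. Math. 46 (1993), 667--753.
\bibitem{Bed} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol and J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.
\bibitem{BT} J. Binney and S. Tremaine, Galactic Dynamics, 2nd ed., Princeton University Press, 2008.
\bibitem{Bo} F. Bouchut, Hypoelliptic regularity in kinetic equations, J. Math. Pures Appl. 81 (2002), 1135--1159.
\bibitem{CM} K. Carrapatoso and S. Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, Ann. PDE 3 (2017), Art. 1.
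\bibitem{De} L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications, J. Funct. Anal. 269 (2015), 1359--1403.
\bibitem{DV} L. Desvillettes and C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, Invent. Math. 159 (2005), 245--316.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, Ann. of Math. 130 (1989), 321--366.
\bibitem{DLM} R. J. DiPerna, P.-L. Lions and Y. Meyer, $L^p$ regularity of velocity averages, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991), 271--287.
\bibitem{FM} Y. Fujigaki and T. Miyakawa, Asymptotic profiles of nonstationary incompressible Navier--Stokes flows in the whole space, SIAM J. Math. Anal. 33 (2001), 523--544.
\bibitem{GSR} F. Golse and L. Saint-Raymond, The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels, Invent. Math. 155 (2004), 81--161.
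\bibitem{Guo} Y. Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002), 391--434.
\bibitem{HZ} D. Hoff and K. Zumbrun, Multi-dimensional diffusion waves for the Navier--Stokes equations of compressible flow, Indiana Univ. Math. J. 44 (1995), 603--676.
\bibitem{LLWW} Y.-C. Lin, M.-J. Lyu, H. Wang and K.-C. Wu, Space-time behavior of the solution to the Boltzmann equation with soft potentials, arXiv:2112.10096.
\bibitem{LWW} Y.-C. Lin, H. Wang and K.-C. Wu, Space-time structure and particle-fluid duality of solutions for Boltzmann equation with hard potentials, arXiv:2411.11253.
\bibitem{Lions} P.-L. Lions, On Boltzmann and Landau equations, Philos. Trans. Roy. Soc. London Ser. A 346 (1994), 191--204.
\bibitem{LM} P.-L. Lions and N. Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics II, Arch. Ration. Mech. Anal. 158 (2001), 195--211.
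\bibitem{LY} T.-P. Liu and S.-H. Yu, Green's function of Boltzmann equation, 3-D waves, Bull. Inst. Math. Acad. Sin. (N.S.) 1 (2006), 1--78.
\bibitem{Se} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.
\bibitem{V} C. Villani, On the Cauchy problem for Landau equation: sequential stability, global existence, Adv. Differential Equations 1 (1996), 793--816.
\bibitem{WW} H. Wang and K.-C. Wu, Solving linearized Landau equation pointwisely, arXiv:1709.00839.
\bibitem{Wi} M. Wiegner, Decay results for weak solutions of the Navier--Stokes equations on $\R^n$, J. London Math. Soc. 35 (1987), 303--313.
\end{thebibliography}

\end{document}
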